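\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bmu}{\mathcal B_\mu}
\newcommand{\cG}{\mathcal G}
\newcommand{\tT}{\widetilde T}
\newcommand{\tmin}{\tau_{\min}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Non-Gaussian fluctuations for the chemical distance]{Non-Gaussian fluctuations for the chemical distance and for first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82B43}
\keywords{Percolation, chemical distance, first-passage percolation, central limit theorem, subadditivity}

\begin{document}

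\begin{abstract}
We prove that the chemical distance in planar Bernoulli percolation does not satisfy a central limit theorem, whatever the centering and the normalization. In each extreme direction of the asymptotic shape outside the oriented percolation cone, the rescaled distance has a non-degenerate subsequential limit whose upper tail is lighter than any Gaussian tail. The same holds for planar first-passage percolation with an exponential moment. In every dimension, a central limit theorem is possible only if the error in the shape theorem is smaller than every power of the distance. No unproved hypothesis on the shape or on the fluctuation exponent is used.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $d\ge2$, and declare the edges of $\Z^d$ open independently with probability $p\in(p_c,1)$. We write $x\leftrightarrow y$ when an open path joins $x$ to $y$. The chemical distance $D(x,y)$ is the least number of edges of such a path. At large scales it is equivalent to a deterministic norm $\mu$, see~\cite{GM04}. The unit ball $\Bmu$ of this norm is the asymptotic shape.

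Garet and Marchand~\cite{GM10} proved that the error $D(0,x)-\mu(x)$ is at most of order $\|x\|_1^{1/2}\log\|x\|_1$. Its variance was later shown to be sublinear~\cite{Dem,CN}. These bounds leave open the law of the error. In the plane, the Kardar--Parisi--Zhang prediction is a Tracy--Widom law, but to our knowledge even a Gaussian limit had not been excluded. Our main result excludes it.

\begin{theorem}\label{thD}
Let $d=2$ and $\chi\in(0,1/5)$. Let $u$ be an extreme point of $\Bmu$ with $\|u\|_1<1$. There exist points $x_k\in\Z^2$ with $\|x_k\|_1\to\infty$ and $x_k/\mu(x_k)\to u$, numbers $s_k\ge\|x_k\|_1^\chi$, and a non-constant real random variable $Z$ such that, conditionally on $\{0\leftrightarrow x_k\}$,
\[
\frac{D(0,x_k)-\mu(x_k)}{s_k}\Longrightarrow Z .
\]
Moreover, for each $\beta<2/(1-\chi)$, we have $\P(Z>t)=O(e^{-t^\beta})$ as $t\to+\infty$.
\end{theorem}

Since we can take $\beta>2$, the variable $Z$ is not Gaussian. By the convergence of types theorem, no centering and no normalization can make $D(0,x_k)$ asymptotically normal. With the conjectured value $\chi=1/3$, the exponent $2/(1-\chi)$ would be $3$, as for the Tracy--Widom law. The condition $\|u\|_1<1$ removes the directions of oriented percolation. It holds for every $u$ when $p$ is below the oriented threshold $\vec p_c$.

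The proof applies to first-passage percolation as well. Give the edges i.i.d.\ weights $\tau_e\in[0,\infty]$ whose law $\nu$ is of one of the following types:
\begin{itemize}
\item[(C)] $\nu=p\delta_1+(1-p)\delta_\infty$ with $p_c<p<1$;
\item[(F)] $\nu(\{0\})<p_c$ and $\E e^{c\tau_e}<\infty$ for some $c>0$.
\end{itemize}
Let $\tmin$ be the minimum of the support of $\nu$. Let $\tau(\gamma)$ be the total weight of a path $\gamma$, and $D(a,b)$ the least weight of a path from $a$ to $b$. The edges of finite weight have a unique infinite cluster $C_\infty$. For $y\in\R^d$, let $y^*$ be the point of $C_\infty$ that is $\ell^1$-closest to the integer part $[y]$, with a translation invariant rule for ties. Following~\cite{GM10}, we work with
\[
T(y,z)=D(y^*,z^*).
\]
In case (F) this is the usual passage time. In both cases, $\mu$ is the associated norm.

Let $0<\chi\le1/2$. We say that a sequence $x_k\in\Z^d$ with $\|x_k\|_1\to\infty$ has \emph{property $\mathrm{NG}(\chi)$} if there are numbers $s_k\ge\|x_k\|_1^\chi$ and a non-constant real random variable $Z$ such that
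\begin{equation}\label{NG}
\frac{T(0,x_k)-\mu(x_k)}{s_k}\Longrightarrow Z
\quad\text{and}\quad
\P(Z>t)=O(e^{-t^\beta})\ \text{ for all }\beta<\frac d{1-\chi}.
\end{equation}

\begin{theorem}\label{thT}
Assume \textup{(C)} or \textup{(F)}.
\begin{enumerate}
\item[(i)] Let $d=2$ and $\chi<1/5$. Let $u$ be an extreme point of $\Bmu$ with $\tmin\|u\|_1<1$. Some sequence with $x_k/\mu(x_k)\to u$ has property $\mathrm{NG}(\chi)$.
\item[(ii)] Let $d\ge2$. Suppose that $\E|T(0,y_k)-\mu(y_k)|/\|y_k\|_1^\chi\to\infty$ for some nonzero $y_k\in\Z^d$. Then some sequence $(x_k)$ has property $\mathrm{NG}(\chi)$. If $y_k/\mu(y_k)\to u$ and $u$ lies on no segment of $\partial\Bmu$, we can require $x_k/\mu(x_k)\to u$.
\end{enumerate}
\end{theorem}

The condition $\tmin\|u\|_1<1$ holds on all of $\partial\Bmu$ if $\tmin=0$ or $\nu(\{\tmin\})<\vec p_c$; see~\cite[Lemma 5.5]{BK93}, applied to $\tau_e\wedge2$ in case (C). This covers all continuous laws of type (F).

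\begin{coro}\label{coro}
\begin{enumerate}
\item[(a)] In any dimension, suppose that $T(0,x)$ is asymptotically normal as $\|x\|_1\to\infty$, for some centering and normalization. Then $\E|T(0,x)-\mu(x)|=O(\|x\|_1^\eps)$ for every $\eps>0$.
\item[(b)] Let $d=2$. Suppose that $\Bmu$ is strictly convex and that $\tmin\|u\|_1<1$ on $\partial\Bmu$. Then, for a residual set of $u\in\partial\Bmu$, the sequence $(T(0,nu))_{n\ge1}$ is not asymptotically normal.
\end{enumerate}
\end{coro}

The recent preprint~\cite{OAI} proves strict convexity for exponential weights in the plane. Granted this, Theorem~\ref{thT}(i) covers every direction of the Eden model, and Corollary~\ref{coro}(b) applies to it. Our proofs do not use~\cite{OAI}.

Let us also say what is not proved. We do not identify $Z$, and we do not prove convergence along a full sequence. The points $x_k$ approach the direction $u$ but need not lie on the ray $\R_+u$. For $d\ge3$, we do not treat the case where the error is subpolynomial.

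Besides a choice of good scales, the proof of~\eqref{NG} has two parts:
\begin{itemize}
\item the upper tail of any limit is light, because many parallel routes are available;
\item the limit is not a constant, that is, the random fluctuations are as large as the bias $\E T(0,x)-\mu(x)$.
\end{itemize}
The second part is the main obstacle. The method of Alexander~\cite{Alex97}, used in~\cite{GM10}, compares these two quantities only up to logarithmic factors, and a limit law does not survive such a loss.

Non-Gaussian limits are known for exactly solvable models of last-passage percolation, see Johansson~\cite{Joh}. Gaussian limits do occur in critical first-passage percolation, at scale $\sqrt{\log n}$, by Kesten and Zhang~\cite{KZ}. They also occur in thin cylinders, by Chatterjee and Dey~\cite{CD}.

Several earlier works are close to ours in method. For rotationally invariant planar models, Basu, Sidoravicius and Sly~\cite{BSS1} use record scales to prove concentration at the scale of the standard deviation and to control the bias; see also~\cite{BSS2,AB}. Our choice of scales is in the same spirit, but on the lattice it has to select the direction too. Alexander~\cite{Alex20} obtains uniform bounds by a multiscale argument, under unproved hypotheses. Ganguly and Hegde~\cite{GH} derive the tail exponents of last-passage percolation from assumed curvature and assumed $n^{1/3}$ fluctuations. The bootstrap of Section~\ref{sectail} is modeled on theirs, and the use of parallel routes goes back to Kesten~\cite{KSF}. The exponent $1/5$ is that of Newman and Piza~\cite{NP}.

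Section~2 collects some estimates and deduces Theorem~\ref{thD} from Theorem~\ref{thT}. Section~3 constructs the good scales. Section~4 bounds the upper tail, and Section~5 proves non-degeneracy. Section~6 shows that good scales always exist in the plane.

\section{Some estimates}

\subsection{Classical estimates}

We measure distances with $\mu$, and $B(y,\ell)$ is the closed $\mu$-ball. Paths are viewed as polygonal curves. Put $\|Y\|_\psi=\inf\{a>0:\E e^{|Y|/a}\le2\}$. This is a norm, and
\[
\E|Y|\le\|Y\|_\psi,\qquad \P(|Y|>t\|Y\|_\psi)\le2e^{-t},\qquad \E\max_{i\le M}|Y_i|\le\log(2M)\max_{i\le M}\|Y_i\|_\psi .
\]
There are constants $c,C,L>0$ such that, for $y,z\in\R^d$, $a\in\Z^d$ and $\ell\ge1$,
\begin{gather}
\E T(y,z)\ge\mu(z-y)-C,\qquad \|T(y,z)-\mu(z-y)\|_\psi\le C(1+\mu(z-y))^{2/3},\label{e1}\\
\P(\mu(y^*-y)>\ell)+\P(\text{the cluster of $a$ is finite, of diameter}\ge\ell)\le Ce^{-c\ell},\label{e2}\\
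\P(T(y,z)>L\ell)\le Ce^{-c\ell}\quad\text{if }\ell\ge\mu(z-y),\label{e3}\\
\P(\text{a self-avoiding path from $a$ has $\ge\ell$ edges and weight}<c\ell)\le Ce^{-c\ell}.\label{e4}
\end{gather}
In case (C), \eqref{e4} is trivial, and the rest follows from Theorem 1.2 and Section 2 of~\cite{GM10}. In case (F), \eqref{e2} and~\eqref{e3} are elementary and~\eqref{e4} is~\cite[Proposition 5.8]{KSF}. Then~\eqref{e1} follows from~\eqref{e3}, from Kesten's exponential concentration at scale $\|z-y\|_1^{1/2}$ in~\cite{K93}, and from Alexander's bound $O(\|z-y\|_1^{1/2}\log\|z-y\|_1)$ on the bias in~\cite{Alex97}. By~\eqref{e4}, geodesics exist.

After enlarging $L$, these estimates give the following locality property.
\begin{itemize}
\item[(Loc)] If $\ell\ge1\vee\mu(z-y)$, then with probability at least $1-Ce^{-c\ell}$, $T(y,z)$ equals a variable that is bounded by $L\ell$ and depends only on the edges in $B(y,L\ell)$.
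\end{itemize}
To build this variable, replace $C_\infty$ in the definition of $y^*,z^*$ by the set of vertices whose cluster reaches distance $\ell$. Then restrict the paths to $B(y,L\ell)$ and truncate.

\subsection{Passage times between balls}

In case (C), $T$ is not a monotone function of the weights, so we need a variant. Let $n\to\infty$ and $r\sim\log^2n$. For $U\subset\R^d$, let $T_U(y,z)$ be the least weight of a path contained in $U$ and going from $B(y,r)$ to $B(z,r)$. Put $\tT=T_{\R^d}$. The variable $T_U(y,z)$ is increasing in the weights and depends only on the edges in $U$.

Let $\cG$ be the event that, for all $y,z\in B(0,nr)$:
\begin{itemize}
\item $y^*\in B(y,r)$ and $|T(y,z)-\mu(z-y)|\le n^{3/4}$;
\item every path of finite weight that starts in $B(y,r)$ and has diameter at least $r$ lies in $C_\infty$;
\item any two vertices of $C_\infty\cap B(y,5r)$ are joined inside $B(y,r^2)$ by a path of weight at most $r^2$.
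\end{itemize}
A union bound with \eqref{e1}--\eqref{e4} gives $\P(\cG)\to1$.

\begin{lemma}\label{glue}
On $\cG$, the following hold for points of $B(0,nr)$.
\begin{enumerate}
\item[(a)] $\tT(y,z)\le T(y,z)\le\tT(y,z)+2r^2$.
\item[(b)] If $\mu(y_i-y_{i-1})\ge3r$ and $U\supset U_i\cup B(y_i,r^2)$ for $1\le i\le m$, then $T_U(y_0,y_m)\le\sum_iT_{U_i}(y_{i-1},y_i)+mr^2$.
\item[(c)] A path from $B(y_0,r)$ to $B(y_m,r)$ that visits $y_1,\dots,y_{m-1}$ in this order has weight at least $\sum_iT(y_{i-1},y_i)-2mr^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality in (a) is clear. If $\mu(z-y)\le4r$, then $T(y,z)\le r^2$. Otherwise, a path of finite weight between the two balls lies in $C_\infty$, and its ends can be joined to $y^*$ and $z^*$. This proves (a), and the same joining proves (b). For (c), cut the path at vertices next to the $y_i$ and apply (a) to each piece.
\end{proof}

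\subsection{Proof of Theorem~\ref{thD}}

Let $x=x_k$ and $s_k$ be given by Theorem~\ref{thT}(i), and take $n=\mu(x)$. Let $E$ be the event that each of $0$ and $x$ is joined by an open path to distance $r/2$. By~\eqref{e2}, $E$ and $\{0\leftrightarrow x\}$ differ by an event of vanishing probability. By the Harris inequality, $\P(0\leftrightarrow x)\ge\P(0\in C_\infty)^2$.

The event $E$ depends on the edges inside $B(0,r)$ and $B(x,r)$, and $\tT(0,x)$ does not depend on these edges. So the two are independent. Finally, on $\cG\cap\{0\leftrightarrow x\}$ we have $D(0,x)=T(0,x)=\tT(0,x)+o(s_k)$. The conditional limit is therefore the variable $Z$ of~\eqref{NG}.\qed

\section{Regular scales}

\subsection{Definitions}

The upper fluctuations are measured by
\[
F(y)=1+\sup_{z\in\R^d}\big\|(T(z,z+y)-\mu(y))^+\big\|_\psi .
\]
By~\eqref{e1} and stationarity,
\begin{equation}\label{Fbounds}
F(y)\le C(1+\mu(y))^{2/3},\qquad \E|T(z,z+y)-\mu(y)|\le CF(y).
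\end{equation}
Also, $F(y)\le C+\|(T(0,y)-\mu(y))^+\|_\psi$.

Let $x\ne0$ and $n=\mu(x)$. Choose a linear form $\mu_x$ with $\mu_x(x)=n$ and $|\mu_x|\le\mu$, and let $H$ be its kernel. For $t\in\R$ and $v\in H$, we write $(t,v)$ for the point $tx+v$. Define
\begin{gather*}
X(y,z)=T(y,z)-\mu_x(z-y),\\
N(t,v)=\mu(tx+v)+\mu(tx-v)-2tn,\qquad K(a)=\{v\in H:N(1,v)\le a\}.
\end{gather*}
The excess $X$ satisfies the triangle inequality. The function $N$ is convex and positively homogeneous on $\R^d$. It is even in $v$ and nonincreasing in $t$, and
\[
0\le\mu-\mu_x\le N,\qquad 2\mu(v)-2n\le N(1,v)\le2\mu(v).
\]
So $K(a)$ is a symmetric convex body in $H$. It contains $H\cap B(0,a/2)$ and is contained in $B(0,n+a/2)$. By convexity,
\begin{equation}\label{Kconv}
K(\lambda a)\subset\lambda K(a)\qquad(\lambda\ge1).
\end{equation}
These bodies replace any assumption on the curvature of $\Bmu$.

Fix $\chi\in(0,1/2]$, and put $\theta=15/16$ and $g(t)=\max(t^\chi,t^\theta)$. Note that $g(tt')\le g(t)g(t')$.

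\begin{defi}\label{reg}
Consider a sequence $(x,s)=(x_k,s_k)$, with choices of $\mu_x$ and of $r\sim\log^2n$. It is \emph{regular}, with constant $C_0$, if $n\to\infty$, $n^\chi\le s=o(n)$, and
\begin{equation}\label{R}
F(t,v)\le C_0\Big(sg(t)+\big(sg(t)\big)^{1/4}N(t,v)^{3/4}\Big)\qquad\text{for all }t\ge1/n,\ v\in H.
\end{equation}
\end{defi}

From now on we drop the index $k$. Limits and the notation $o(\cdot)$ refer to $k\to\infty$ with all other parameters fixed. The constants $c,C$ may depend on $d,\nu,\chi,C_0$.

If $(x,s)$ is regular and $\lambda>0$ is fixed, then $(\lambda x,sg(\lambda))$ is regular with the same $C_0$, $\mu_x$ and $r$. For this \emph{rescaled sequence}, the body $K(a)$ becomes $\lambda K(a/\lambda)$. We will often use the following consequence of~\eqref{R}:
\begin{equation}\label{Xpsi}
\|X(z,z+(t,v))^+\|_\psi\le C\big(st^\chi+N(t,v)\big)\qquad(1/n\le t\le6).
\end{equation}

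Here is the central statement. It is proved in Sections~\ref{sectail} and~\ref{secnd}.

\begin{prop}\label{main}
Let $(x,s)$ be regular with $s=F(x)$. Then $X(0,x)/s$ is tight. Each of its subsequential limits $Z$ is non-constant, and satisfies $\P(Z>t)=O(e^{-t^\beta})$ for all $\beta<d/(1-\chi)$.
\end{prop}

In this situation a subsequence of $([x_k])$ has property $\mathrm{NG}(\chi)$. Indeed $X(0,x)=T(0,[x])-\mu([x])+O(1)$, and we may multiply $s$ by a constant.

\subsection{Existence of regular sequences}

For a linear form $\rho$ with $|\rho|\le\mu$, put
\[
\Delta_\rho=\mu-\rho,\qquad G_\rho(y)=\frac{F(y)^4}{(F(y)+\Delta_\rho(y))^3}\le F(y),\qquad g_0(t)=\max(t^\chi,t^{3/4}).
\]
In this subsection all points have norm at least $1$. We call $x$ a \emph{peak} for $\rho$ if $G_\rho(x)\ge\mu(x)^\chi$ and
\[
G_\rho(y)\le2g_0\big(\mu(y)/\mu(x)\big)\,G_\rho(x)\qquad\text{for all }y.
\]

\begin{lemma}\label{peaks}
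\begin{enumerate}
\item[(a)] If $G_\rho(y_0)\ge2M\mu(y_0)^\chi$ for some $y_0$ and some $M\ge1$, then $\rho$ has a peak $x$ with $\mu(x)\ge cM$. Every peak satisfies $\Delta_\rho(x)\le C\mu(x)^{8/9}$.
\item[(b)] If $x_k$ is a peak for $\rho_k$ and $\mu(x_k)\to\infty$, then $(x_k,F(x_k))$ is regular.
\item[(c)] If $\rho(u)=\mu(u)=1$ and $G_\rho/\mu^\chi$ is bounded, then $(nu,n^\chi)$ is regular, with $\mu_x=\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $w(\ell)=\mu(y_0)^\chi g_0(\ell/\mu(y_0))$, so that $w(\ell)\ge\ell^\chi$. By~\eqref{Fbounds}, the function $G_\rho(y)/w(\mu(y))$ is bounded, and its supremum is at least $2M$. Choose $x$ where it is at least half this supremum. Since $w(\ell')/w(\ell)\le g_0(\ell'/\ell)$, the point $x$ is a peak. Moreover $M\le G_\rho(x)\le C\mu(x)^{2/3}$. For any peak, $G_\rho(x)\ge1$ gives $\Delta_\rho(x)^3\le F(x)^4\le C\mu(x)^{8/3}$.

(b) and (c). In both cases we have $n^\chi\le s=o(n)$ and
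\[
G_\rho(y)\le Cg_0(\mu(y)/n)\,\frac{s^4}{(s+\Delta_\rho(x))^3}\qquad\text{for all }y.
\]
Let $y=(t,v)$ with $t\ge1/n$. Then $1\le tn\le\mu(y)\le tn+N(y)$.

If $N(y)>tn$, then $F(y)\le CN(y)^{2/3}$ by~\eqref{Fbounds}. This implies~\eqref{R}, because $N(y)\ge1$ and $sg(t)\ge1$.

Otherwise $\mu(y)\le2tn$. We have $\Delta_\rho(tx+v)+\Delta_\rho(tx-v)=2t\Delta_\rho(x)+N(y)$, so $\Delta_\rho(y)\le2t\Delta_\rho(x)+N(y)$. Hence
\[
F(y)^4\le Cs\,g_0(t)\,\big(F(y)+2ts+N(y)\big)^3.
\]
Thus $F(y)\le Csg_0(t)+C(sg_0(t))^{1/4}(ts+N(y))^{3/4}$. Since $g_0\le g$ and $g_0(t)^{1/4}t^{3/4}\le g(t)$, we get~\eqref{R}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thT}(ii) and Corollary~\ref{coro}(a)]
Take $\rho_k=\mu_{y_k}$, so that $G_{\rho_k}(y_k)=F(y_k)$. By~\eqref{Fbounds} and Lemma~\ref{peaks}, there are peaks $x_k$ for $\rho_k$ with $\mu(x_k)\to\infty$, and Proposition~\ref{main} applies to them.

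Suppose that $y_k/\mu(y_k)\to u$, and let $(\rho,u')$ be a limit point of $(\rho_k,x_k/\mu(x_k))$. Then $\rho(u)=1$, and $\rho(u')=1$ by Lemma~\ref{peaks}(a). So $[u,u']\subset\partial\Bmu$, which forces $u'=u$ under our assumption on $u$. The corollary follows by the convergence of types theorem.
\end{proof}

\subsection{Joining a net}

In the rest of this section and in the next two, $(x,s)$ is regular. Our estimates are uniform under translations of $\R^d$, so we put base points at the origin. Set
\[
W_A=\{(t,v):|t|\le1,\ v\in K(As)\}.
\]
The next lemma lets us move the ends of a path to a net, at a small cost. It matters that the size of the net does not depend on $n$.

\begin{lemma}\label{net}
Fix $A,R\ge1$ and $\delta\in(0,1]$. Let $\Sigma\subset RW_A$ be a deterministic set. There is a deterministic map $\pi:\Sigma\to\Sigma$ with at most $(3R/\delta)^d$ values, such that $y-\pi y\in\delta W_A$, and such that the points $\underline y=\pi y-8\delta x$ and $\overline y=\pi y+8\delta x$ satisfy
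\[
\E\sup_{y\in\Sigma}\big(X(\underline y,y)^++X(y,\overline y)^+\big)\le CAs\,\delta^\chi\log(3R/\delta)+o(s).
\]
\end{lemma}

\begin{proof}
Let $\delta_j=2^{-j}\delta$ for $0\le j\le J$, where $\delta_J\in[1/n,2/n)$. Take a maximal $\delta_j$-separated subset of $\Sigma$, for the norm with unit ball $W_A$. It has at most $(3R/\delta_j)^d$ points. Let $\pi_jy$ be a point of this subset within $\delta_j$ of $y$. Put $\pi=\pi_0$ and $y_j=\pi_jy+8\delta_jx$. Then
\[
X(y,\overline y)\le X(y,y_J)+\sum_{j<J}X(y_{j+1},y_j),\qquad y_j-y_{j+1}\in2\delta_j(2x+W_A).
\]
On $2\delta_j(2x+W_A)$ we have $N\le2\delta_jAs$. So $\|X(y_{j+1},y_j)^+\|_\psi\le CAs\delta_j^\chi$ by~\eqref{Xpsi}. There are at most $(6R/\delta_j)^{2d}$ pairs $(y_{j+1},y_j)$. The expected supremum of the sum is therefore at most
\[
CAs\sum_j\delta_j^\chi\log(3R/\delta_j)\le CAs\,\delta^\chi\log(3R/\delta).
\]
Since $W_A\subset B(0,3n)$, we have $\mu(y_J-y)\le C$. By~\eqref{e1}, the term $X(y,y_J)$ contributes $O(\log n)=o(s)$. The argument for $\underline y$ is the same, with $\pi_jy-8\delta_jx$ in place of $y_j$.
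\end{proof}

\subsection{Confinement of fast paths}

A \emph{bond} is a deterministic pair $(y,z)$ with $z-y=x+v$ and $v\in K(s)$. Its \emph{$A$-tube} is $y+\Omega(A)$, where
\[
\Omega(A)=\{(t,v):-1\le t\le2,\ v\in4K(As)\}.
\]

\begin{lemma}\label{conf}
For each $\eta>0$ there is $A_0=A_0(\eta,d,\nu,\chi,C_0)$ with the following property. Let $A\ge A_0$ and let $(y,z)$ be a bond. With probability at least $1-\eta-o(1)$, every path from $B(y,r)$ to $B(z,r)$ that leaves the $A$-tube has weight greater than $n+As$.
\end{lemma}

\begin{proof}
Take $y=0$. Such a path passes through a point $w\in\partial\Omega(A)$. On $\cG$, by Lemma~\ref{glue}(c), its weight is at least $n+X(0,w)+X(w,z)-4r^2$. So it suffices to show that $X(0,w)+X(w,z)\ge2As$ for all such $w$.

On the faces $t=-1$ and $t=2$ we have $\mu(w)+\mu(z-w)\ge3n$, and the claim holds on $\cG$.

Let $\Sigma$ be the lateral boundary of $\Omega(A)$, on which $N(4,v)=4As$. Apply Lemma~\ref{net} to $\Sigma$, with $R=4$ and $\delta\le1/16$. For $w\in\Sigma$, write $\pi w=(t',v')$ and put
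\[
a=(t'+8\delta-4,0),\qquad b=(t'-8\delta+4,0).
\]
Then $\overline w-a=(4,v')$ and $b-\underline w=(4,-v')$. Hence
\[
X(a,\overline w)+X(\underline w,b)=4As+\big[T(a,\overline w)-\mu(4,v')\big]+\big[T(\underline w,b)-\mu(4,-v')\big].
\]
By~\eqref{Fbounds} and~\eqref{R}, each bracket has $L^1$ norm at most $CA^{3/4}s$. The left side is at most
\[
X(0,w)+X(w,z)+X(w,\overline w)+X(\underline w,w)+X(a,0)+X(z,b).
\]
The vectors $-a$ and $b-z$ have $t$-coordinate in $[3/2,5]$ and satisfy $N\le s$. So $\E X(a,0)^++\E X(z,b)^+\le Cs$ by~\eqref{Xpsi}. Summing over the values of $\pi$, we obtain
\[
\E\sup_{w\in\Sigma}\big(4As-X(0,w)-X(w,z)\big)^+\le CAs\big(\delta^\chi\log(12/\delta)+\delta^{-d}A^{-1/4}\big)+o(s).
\]
Choose $\delta$ small, then $A$ large, and apply the Markov inequality.
\end{proof}

\section{The upper tail}\label{sectail}

\subsection{Routes inside a tube}

The \emph{cost} of a bond $(y,z)$ is
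\[
Y=\big(T_{y+\Omega(1)}(y,z)-n\big)^+/s\in[0,\infty].
\]
It depends only on the edges of the $1$-tube. Let $\mathsf p(t)$ be the supremum of $\limsup\P(Y>t)$ over all regular sequences with constant $C_0$ and all sequences of bonds.

For an integer $m\ge2$, an \emph{$m$-bond} is a bond of the rescaled sequence $(x/m,sm^{-\chi})$. Its cost and its tubes are those of that sequence. Thus its displacement is $x/m+w$ with
\[
w\in K_m:=\tfrac1mK(m^{1-\chi}s),
\]
and its $A$-tube is a translate of $\{(t,v):-\frac1m\le t\le\frac2m,\ v\in\frac4mK(Am^{1-\chi}s)\}$.

Cutting a bond into $m$ equal parts gives a chain of $m$-bonds. By~\eqref{Kconv}, if $1\le A\le m^\chi/2$, their $A$-tubes lie in the $1$-tube of the original bond. So do the balls of radius $r^2$ around their ends, for large $k$.

In a chain of consecutive $m$-bonds, the costs $Y_i$ are independent within each class of $i$ modulo $4$. For fixed $m$, we bound $\limsup\P(\sum Y_i\ge t)$ by passing to a subsequential weak limit of $(Y_i)$ in $[0,\infty]^m$. This limit has the same independence property, and its coordinates have tails at most $\mathsf p$.

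\begin{lemma}\label{chain}
There is a constant $C_1$ such that, for all $m$ and all chains of at most $m$ consecutive $m$-bonds, $\limsup\P(\sum_iY_i\ge C_1m)\le e^{-m}$.
\end{lemma}

\begin{proof}
\emph{Step 1: a stretched exponential bound on $\mathsf p$.} Let $(y,z)$ be a bond and let $A$ be large. Consider two events:
\begin{itemize}
\item $E_1=\{T_{y+\Omega(A)}(y,z)>n+As\}$;
\item $E_2$, the event described in Lemma~\ref{conf}, whose probability is eventually at least $1/2$.
\end{itemize}
Both are increasing in the weights. On $E_1\cap E_2\cap\cG$ we have $X(y,z)>As$. The Harris inequality and~\eqref{Xpsi} give
\[
\P(E_1)\le2\P(E_1\cap E_2)\le4e^{-cA}+o(1).
\]
Now cut a bond into $m$ equal parts, and apply this bound to each part with $A=m^\chi/2$. If $E_1$ fails for every part, Lemma~\ref{glue}(b) shows that the cost of the bond is at most $mAm^{-\chi}+o(1)=m/2+o(1)$. So $\mathsf p(m)\le4me^{-cm^\chi}$ for large $m$, and $\mathsf p(t)=O(e^{-t^{\chi/2}})$.

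\emph{Step 2: improving the exponent.} Suppose that $\mathsf p(t)=O(e^{-t^\alpha})$ with $0<\alpha\le1$, and fix $\eta>0$. Cut a bond into $m$ parts, and let $Y_i$ be weak limits of their costs. Put $Y_i'=(Y_i-m^\eta)^+$. For large $m$, we have $\E\exp((Y_i')^\alpha/2)\le1+1/m$. Since $(\sum Y_i')^\alpha\le\sum(Y_i')^\alpha$, H\"older's inequality over the four classes gives
\[
\E\exp\Big(\tfrac18\big(\textstyle\sum_iY'_i\big)^\alpha\Big)\le e,\qquad\text{so}\qquad\P\big(\textstyle\sum_iY_i\ge2m^{1+\eta}\big)\le e^{1-m^\alpha/8}.
\]
On $\cG$, the cost of the bond is at most $m^{-\chi}$ times the total cost of its parts, plus $o(1)$. Hence $\mathsf p(3m^{1+\eta-\chi})\le e^{1-m^\alpha/8}$. It follows that $\mathsf p(t)=O(e^{-t^{\alpha'}})$ for all $\alpha'<\alpha/(1-\chi)$.

After finitely many such steps, $\mathsf p(t)=O(e^{-t})$. H\"older's inequality then gives $\E\exp(\sum_iY_i/8)\le C^m$ for the weak limits, and the lemma follows.
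\end{proof}

\subsection{Parallel routes}

\begin{prop}\label{tail}
For each $\beta<d/(1-\chi)$, there is $C_\beta$ such that every regular sequence satisfies $\limsup\P(X(0,x)>ts)\le C_\beta e^{-t^\beta}$ for all $t\ge1$.
\end{prop}

\begin{proof}
Put $C_2=6C_1+3$. For $0\le\lambda<1$ and $t\ge1$, let $\mathsf q_\lambda(t)$ be the supremum of
\[
\limsup\P\big(X(y,y+x+v)>C_2ts\big)
\]
over regular sequences with constant $C_0$ and over deterministic $y\in\R^d$, $v\in\lambda K(ts)$. Call $\alpha$ \emph{admissible} if $\mathsf q_\lambda(t)=O(e^{-t^\alpha})$ for every $\lambda<1$.

For such $v$ we have $N(1,v)\le ts$, and $F(1,v)\le2C_0t^{3/4}s$ by~\eqref{R}. So $\mathsf q_\lambda(t)\le2e^{-ct^{1/4}}$, and $1/8$ is admissible.

Fix $\beta$, and choose $\eta\in(0,1)$ with $d-\eta(d-1)>\beta(1-\chi)$. Let $\lambda'=(1+\lambda)/2$. For large $t$, put
\[
m=\lceil t^{1/(1-\chi)}\rceil,\qquad j=\lceil m^{1-\eta}\rceil,\qquad\eps=j/m\le1/6 .
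\]
Then $t\le m^{1-\chi}\le2t$ and $v/m\in\lambda K_m$. Let $M=\lfloor((\lambda'-\lambda)j/12)^{d-1}\rfloor$. By comparing volumes in $H$, we find $V_1,\dots,V_M\in(\lambda'-\lambda)jK_m$ such that $V_l-V_{l'}\notin12K_m$ for $l\ne l'$. Define
\[
a_l=y+\eps(x+v)+V_l,\qquad b_l=y+(1-\eps)(x+v)+V_l.
\]

Cut $[a_l,b_l]$ into $m-2j$ equal parts; these are $m$-bonds. If a $1$-tube of chain $l$ met a $1$-tube of chain $l'$, we would have $V_l-V_{l'}\in3K_m+8K_m$. So the $M$ chains are independent. By Lemma~\ref{chain}, with probability at least $1-e^{-mM}-o(1)$, one of them has total cost less than $C_1m$. On $\cG$, this chain satisfies
\[
X(a_l,b_l)\le C_1m^{1-\chi}s+o(s)\le C_2ts/3.
\]

It remains to join $y$ to $a_l$ and $b_l$ to $y+x+v$. These displacements are $\eps x+(\eps v\pm V_l)$, and
\[
\eps v\pm V_l\in\lambda'jK_m\subset\lambda'\eps K(2ts)\subset\lambda'\eps K\big(ts/(3\eps)\big).
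\]
The last set is $\lambda'$ times the body $K(t'\eps^\chi s)$ of the rescaled sequence $(\eps x,\eps^\chi s)$, where $t'=t\eps^{-\chi}/3$. So each of these $2M$ excesses is greater than $C_2ts/3$ with probability at most $\mathsf q_{\lambda'}(t')+o(1)$. Therefore
\[
\mathsf q_\lambda(t)\le e^{-mM}+2M\,\mathsf q_{\lambda'}(t').
\]
For large $t$, we have $mM\ge t^\beta$ and $t'\ge c\,t^{1+\eta\chi/(1-\chi)}$, and $M$ is at most a power of $t$. Thus, if $\alpha$ is admissible, so is $\min(\beta,(1+\eta\chi)\alpha)$. After finitely many steps, $\beta$ is admissible. Since $\beta<d/(1-\chi)$ was arbitrary, the factor $C_2$ can be absorbed.
\end{proof}

\section{Non-degeneracy of the limit}\label{secnd}

We show that $X(0,x)/s$ can be small and that it can be large.

\subsection{Small values of the excess}

At a much larger scale, the excess of a geodesic per unit length is small. We cut such a geodesic into short pieces and select a small fraction of them. Their translates then form a fast route from $0$ to $x$. The number of pieces does not depend on $n$, so the Harris inequality gives this route a probability that is bounded below.

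\begin{prop}\label{small}
For every regular sequence and every $\eta>0$,
\[
\liminf\P(X(0,x)\le\eta s)>0.
\]
\end{prop}

\begin{proof}
Write $W=W_1$. This set contains $B(0,s/4)$, so vectors of norm $O(r)$ lie in $o(1)W$. Fix a large $m$ and a small $\eps>0$, to be chosen at the end.

\emph{Step 1: a long geodesic.} Apply~\eqref{Xpsi} and Lemma~\ref{conf} to the rescaled sequence $(mx,m^\theta s)$. We get a constant $A$, independent of $m$, such that the following holds with probability at least $4/5-o(1)$. We have $X(0,mx)\le Am^\theta s$, and a geodesic $\gamma$ from $0^*$ to $(mx)^*$ stays in
\[
\{(t,v):-m\le t\le2m,\ v\in4mK(Am^{\theta-1}s)\}.
\]
This set is contained in $4mW$ as soon as $Am^{\theta-1}\le1$, which we assume.

Put $w_0=0^*$, and let $w_i$ be the last point of $\gamma$ in $w_{i-1}+\eps W$. Stop when $w_M=(mx)^*$. The points $w_0,\dots,w_{M-1}$ are $\eps$-separated for the norm with unit ball $W$. Hence $M\le M_0:=(12m/\eps)^d$. On $\cG$, Lemma~\ref{glue}(c) gives
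\[
\sum_{i=1}^MX(w_{i-1},w_i)\le Am^\theta s+o(s).
\]

\emph{Step 2: deterministic pieces.} Apply Lemma~\ref{net} with $\Sigma=4mW$. Choose $\delta\le\eps/(20M_0)$ so small that the supremum in that lemma is at most $s/(2M_0)$ with probability at least $9/10$. Let $a_i=\underline{w_{i-1}}$, $b_i=\overline{w_i}$ and $e_i=b_i-a_i$. On the above events, for large $k$,
\begin{equation}\label{pieces}
e_i\in2\eps W,\qquad\sum_ie_i\in mx+\eps W,\qquad\sum_iX(a_i,b_i)\le(Am^\theta+2)s .
\end{equation}
The pairs $(a_i,b_i)$ belong to a deterministic family of at most $P=(12m/\delta)^{2d}$ pairs. Put $\kappa=1/(10P)$. For each pair $(a,b)$ of the family, let $\xi(a,b)$ be a $\kappa$-quantile of $X(a,b)$:
\[
\P\big(X(a,b)<\xi(a,b)\big)\le\kappa\le\P\big(X(a,b)\le\xi(a,b)\big).
\]
With probability at least $9/10$, all the pairs satisfy $X(a,b)\ge\xi(a,b)$.

The events considered so far have a nonempty intersection for large $k$. So there is a \emph{deterministic} list of $M\le M_0$ pairs that satisfies~\eqref{pieces} with $\xi_i=\xi(a_i,b_i)$ in place of $X(a_i,b_i)$.

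\emph{Step 3: selection.} Put $h=(4d+2)\eps$, and assume $h<1$. Minimize $\sum c_i\xi_i$ over the polytope
\[
\Big\{c\in[0,1]^M:\ \sum_ic_ie_i=\frac{1-h}m\sum_ie_i\Big\}.
\]
The constant vector $(1-h)/m$ belongs to this polytope, so the minimum is at most $(Am^\theta+2)s/m$. It is reached at a vertex, and a vertex has at most $d$ coordinates outside $\{0,1\}$. Round each such coordinate to $0$ if $\xi_i\ge0$, and to $1$ otherwise. This does not increase $\sum c_i\xi_i$. We obtain a set $I$ of indices with
\[
\sum_{i\in I}\xi_i\le\frac{Am^\theta+2}m\,s,\qquad e_0:=x-\sum_{i\in I}e_i\in\frac h2(2x+W).
\]
By~\eqref{Xpsi}, $X(0,e_0)\le Ch^\chi s$ with probability at least $1/2$. Put $(a_0,b_0)=(0,e_0)$ and $\xi_0=Ch^\chi s$.

\emph{Step 4: concatenation.} Translate the pairs $(a_i,b_i)$, $i\in I\cup\{0\}$, by vectors of $\Z^d$ so as to place them end to end from $0$ to $x$, up to gaps of bounded size. For each translated pair $(a_i',b_i')$, consider the event
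\[
\{\tT(a_i',b_i')\le\mu_x(e_i)+\xi_i\}.
\]
It is decreasing in the weights. By Lemma~\ref{glue}(a) and stationarity, its probability is at least $\kappa-o(1)$. By the Harris inequality, all these events occur together with probability at least $\kappa^{M_0+1}-o(1)$. If $\cG$ occurs as well, then
\[
X(0,x)\le\Big(\frac{Am^\theta+2}m+Ch^\chi+o(1)\Big)s.
\]
This is at most $\eta s$ if $m$ is large and $\eps$ is small.
\end{proof}

\subsection{Large values of the excess}

We must check that the norm defining $F(x)$ is not produced by events of vanishing probability.

\begin{lemma}\label{UI}
For every regular sequence and every $b>0$, $\E\exp(bX(0,x)^+/s)$ stays bounded.
\end{lemma}

\begin{proof}
Fix $m$ and let $Z_i=X((i-1)x/m,ix/m)^+$. Then $X(0,x)^+\le\sum_{i=1}^mZ_i$, and $\|Z_i\|_\psi\le Cm^{-\chi}s$ by~\eqref{Xpsi}.

Property (Loc), with $\ell=n/m$, gives variables $Z_i'\in[0,Ln/m]$ with $\P(Z'_i\ne Z_i)\le Ce^{-cn/m}$. They are independent within each class of $i$ modulo $L'=\lceil2L\rceil+1$. Choose $m$ such that $bL'Cm^{-\chi}\le1$. Since $s\to\infty$,
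\[
\E e^{bL'Z_i'/s}\le2+Ce^{bL'Ln/(ms)-cn/m}=2+o(1).
\]
H\"older's inequality then gives $\E\exp(b\sum_iZ_i'/s)\le3^m$ for large $k$.

By~\eqref{e3} and Jensen's inequality, $\E e^{2bT(0,x)/s}\le e^{Cbn/s}$. By the Cauchy--Schwarz inequality, the event that $Z'_i\ne Z_i$ for some $i$ contributes at most $(Cme^{Cbn/s-cn/m})^{1/2}=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
Tightness follows from~\eqref{Fbounds}. Let $Z$ be the limit along a subsequence. Proposition~\ref{tail} gives the tail bound. Proposition~\ref{small} gives $\P(Z\le\eta)>0$ for all $\eta>0$. So it suffices to show that $\P(Z>0)>0$.

If this fails, then $X(0,x)^+/s\to0$ in probability. By Lemma~\ref{UI} with $b=4$, we get $\E\exp(2X(0,x)^+/s)\to1$. Hence $\|X(0,x)^+\|_\psi\le s/2$ for large $k$. This gives $s=F(x)\le C+s/2$, which is impossible since $s\to\infty$.
\end{proof}

\section{Polynomial fluctuations in the plane}

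Let $d=2$, and let $|\cdot|$ be the Euclidean norm. Following~\cite{NP}, call $u\in\partial\Bmu$ a \emph{direction of curvature} if some Euclidean disk contains $\Bmu$ and has $u$ on its boundary. Let $\rho$ be the linear form equal to $1$ on the tangent to the disk at $u$. Then $|\rho|\le\mu$, and
\begin{equation}\label{curv}
1-\rho(z)\ge c_u|z-u|^2\qquad\text{for all }z\in\Bmu.
\end{equation}
The closed convex hull of the directions of curvature is $\Bmu$. Indeed, suppose that a line strictly separates them from some $z\in\Bmu$. Take a center very far away on their side of the line. The point of $\Bmu$ farthest from this center is a direction of curvature on the side of $z$, a contradiction. By Milman's theorem, every extreme point of $\Bmu$ is therefore a limit of directions of curvature.

The next statement is a form of the bound of Newman and Piza that suits our setting. We prove it by a change of measure, as in~\cite{Cha}, and by local modifications, as in~\cite{BK93}. Its constants may depend on $u$.

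\begin{prop}\label{plane}
Let $u$ be a direction of curvature with $\tmin\|u\|_1<1$, and let $\chi<1/5$. Then $G_\rho/\mu^\chi$ is unbounded on $\{\mu\ge1\}$.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{peaks}(c), $(x,s)=(nu,n^\chi)$ is regular. By~\eqref{Fbounds} and Lemma~\ref{conf}, we can fix $A$ such that the following holds with probability at least $4/5$ for large $n$:
\begin{itemize}
\item $\cG$ occurs and $|X(0,x)|\le As/2$;
\item the paths realizing $\tT(0,x)$ stay in $\Omega(A)$.
\end{itemize}
For $v\in K(As)$, apply~\eqref{curv} to $z=(x+v)/\mu(x+v)$. This gives $|v|\le C\sqrt{ns}$. So the number of edges in $U=2\Omega(A)$ satisfies $|U|\le Cn^{(3+\chi)/2}$. Let $f$ be $T_U(0,x)-n$, truncated so as to lie in $[-As,As]$.

\emph{Step 1: the optimal path has many slow stretches.} Fix $\tau_1>\tmin$ with $\tau_1\|u\|_1<1$. By~\eqref{curv}, $\Delta_\rho$ vanishes only on $\R_+u$. By compactness, there is $\zeta_0>0$ such that every $y$ satisfies
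\begin{equation}\label{alt}
\mu(y)\ge(\tau_1+2\zeta_0)\|y\|_1\qquad\text{or}\qquad\Delta_\rho(y)\ge2\zeta_0\|y\|_1.
\end{equation}
Fix a small $\zeta\in(0,\zeta_0)$, then a large integer $R$.

Take a self-avoiding path from $B(0,r)$ to $B(x,r)$. Cut it each time it reaches $\ell^1$-distance $R$ from the previous cut, and discard the last incomplete piece. We get $M\ge cn/R$ stretches, with displacements $y_i$ and weights $\sigma_i$. Call a stretch \emph{slow} if $\sigma_i\ge\tau_1R+1$, and \emph{abnormal} if $\sigma_i\le\mu(y_i)-\zeta R$.

By~\eqref{e1} and~\eqref{e2}, two given vertices at $\ell^1$-distance $R$ are joined by an abnormal stretch with probability at most $Ce^{-c\zeta R^{1/3}}$. The stretches are edge-disjoint. By the BK inequality~\cite{BK85}, the probability that some such path has more than $\zeta M$ abnormal stretches is at most
\[
Cr^2\sum_{M\ge cn/R}(8R)^M\big(Ce^{-c\zeta R^{1/3}}\big)^{\zeta M}.
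\]
This is $o(1)$ if $R$ is large enough. Let $\mathcal H$ be the event that no such path exists and that the two properties listed above hold. Then $\P(\mathcal H)\ge3/4$ for large $n$.

On $\mathcal H$, consider a self-avoiding path realizing $\tT(0,x)$. It satisfies
\[
\sum_i(\sigma_i-\rho(y_i))\le As+O(r)=o(n).
\]
Each term of this sum is at least $-CR$. It is at least $-\zeta R$ if the stretch is not abnormal. If the stretch is neither abnormal nor slow, the first alternative in~\eqref{alt} fails, and the term is at least $\zeta_0R$. If fewer than $M/2$ stretches were slow, the sum would be at least
\[
RM\big((\tfrac12-\zeta)\zeta_0-\zeta-C\zeta\big)\ge cn,
\]
provided $\zeta$ is small. So at least $M/2$ stretches are slow.

\emph{Step 2: a change of measure.} Call an edge \emph{fast} if $\tau_e\le\tau_1$. Let $\phi=\nu([0,\tau_1])>0$, and let $\nu_1$ be $\nu$ conditioned on $[0,\tau_1]$. Under $\P_\eta$, the edges of $U$ have law $\nu_\eta=(1-\eta)\nu+\eta\nu_1$, and the other edges keep the law $\nu$. The density of $\P_\eta$ with respect to $\P$ has second moment at most $(1+\eta^2/\phi)^{|U|}$. Hence $\P_\eta(\mathcal H)\ge1/2$ for $\eta\le\eta_0:=c|U|^{-1/2}$.

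Let $\omega$ be the configuration of weights, and let $\Lambda$ be a set of edges of $U$. Define $\omega^\Lambda$ by replacing each non-fast weight in $\Lambda$ with an independent sample of $\nu_1$. Under $\P_\eta$, the weights of $\omega^\Lambda$ in $\Lambda$ have law $\nu_1$. Since $\nu_1-\nu=(\nu_1-\nu_\eta)/(1-\eta)$,
\[
-\frac{d}{d\eta}\E_\eta f=\frac1{1-\eta}\sum_{e\subset U}I_e,\qquad\text{where }I_e=\E_\eta\big[f(\omega)-f(\omega^{\{e\}})\big]\ge0.
\]
Now modify the edges of $\Lambda$ one at a time. Each intermediate configuration has density at most $\phi^{-|\Lambda|}$ with respect to $\P_\eta$, and $f$ is increasing in the weights. Therefore
\[
\E_\eta\big[f(\omega)-f(\omega^\Lambda)\big]\le\phi^{-|\Lambda|}\sum_{e\in\Lambda}I_e .
\]

For a vertex $a\in\Omega(A)$, let $\Lambda_a$ be the set of edges in the $\ell^1$-ball of radius $R$ around $a$. For large $n$, these edges lie in $U$. On $\mathcal H$, we have $f=\tT(0,x)-n\ge-As+1$. Suppose that a slow stretch of the optimal path starts at $a$. In $\omega^{\Lambda_a}$, this stretch can be replaced with a path of weight at most $\tau_1R$. So $f(\omega)-f(\omega^{\Lambda_a})\ge1$.

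Summing over $a$ and using Step 1, we find $\sum_eI_e\ge c'n$ for all $\eta\le\eta_0$. Here $c'>0$ does not depend on $n$. Integrating over $[0,\eta_0]$ gives
\[
2An^\chi\ge c'n\eta_0\ge c''n^{(1-\chi)/4}.
\]
This is false for large $n$, since $\chi<1/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thT}(i)]
Take directions of curvature $u_k\to u$ with $\tmin\|u_k\|_1<1$, and let $\rho_k$ be the associated forms. By Proposition~\ref{plane} and Lemma~\ref{peaks}(a), each $\rho_k$ has peaks of arbitrarily large norm. By~\eqref{curv} and the bound on $\Delta_{\rho_k}$ in Lemma~\ref{peaks}(a), their directions converge to $u_k$.

So we can choose a peak $x_k$ for $\rho_k$ with $\mu(x_k)\ge k$ and $|x_k/\mu(x_k)-u_k|\le1/k$. The sequence $(x_k,F(x_k))$ is regular by Lemma~\ref{peaks}(b), and Proposition~\ref{main} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro}(b)]
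Fix $\chi<1/5$. Let $\operatorname{dist}(y)$ be the Kolmogorov distance from the law of $T(0,y)$ to the set of non-degenerate Gaussian laws.

We claim that there is $\delta>0$ such that $\operatorname{dist}(y)\ge\delta$ whenever $\mu(y-x)<2$ for some peak $x$ with $\mu(x)\ge1/\delta$. Otherwise, there would be peaks $x_k\to\infty$ and nearby points $y_k$ such that $T(0,y_k)$ is asymptotically normal. Since $T(0,y_k)-T(0,x_k)$ is tight and $F(x_k)\to\infty$, this would contradict Proposition~\ref{main}.

Let $O_j$ be the set of $u\in\partial\Bmu$ such that $\mu(nu-x)<2$ for some integer $n\ge1$ and some peak $x$ with $\mu(x)\ge j$. This set is open. It contains the directions of all peaks of norm at least $j$. Every point of $\partial\Bmu$ is extreme, so the previous proof shows that $O_j$ is dense. For $u$ in the residual set $\bigcap_jO_j$, we have $\operatorname{dist}(nu)\ge\delta$ for infinitely many $n$.
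\end{proof}

\end{document}
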